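\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\define}{\textbf}
\renewcommand{\phi}{\varphi}
\renewcommand{\setminus}{\smallsetminus}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Gr}{Gr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{ntheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

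\begin{document}

\title{Anisotropic Tubes and Quartic Double Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14E08 (primary), 14D06, 14C30, 11E04 (secondary)}
\keywords{stable rationality, $R$-equivalence, quadratic forms, monodromy}

\begin{abstract}
We prove that a double cover of complex projective $n$-space branched along a very general quartic is neither stably rational nor retract rational when $n \ge 19$. More strongly, it is not stably birational to any variety of dimension less than $\lfloor (n-3)/4 \rfloor$. The obstruction is a set of points over a Laurent series field which is cut out by conditions on valuations, and which no rational curve can leave. It is built from a quadratic form whose anisotropy follows from the Hodge theory of double covers of Grassmannians.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

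Let $f$ be a complex polynomial of degree four in $n$ variables which defines a smooth hypersurface in $\P^n$. The corresponding \define{quartic double space} $X$ is the double cover of $\P^n$ with affine equation $w^2 = f$. It is a Fano manifold of index $n-1$, as is a cubic hypersurface of the same dimension. Whether such a variety is stably rational is a question going back to Artin and Mumford \cite{AM}, whose stably irrational unirational threefold is a nodal quartic double solid. For very general $f$, the answer was shown to be negative by Voisin \cite{Voisin} when $n = 3$, and by Hassett, Pirutka and Tschinkel \cite{HPT} when $n = 4$. We know of no other dimension in which the question is settled in the literature (cf. \cite{DKZ}). Our main result is the following.

\begin{ntheorem}[Theorem~\ref{t:main}]
Let $X$ be a very general complex quartic double space of dimension $n \ge 19$. Then $X$ is not retract rational, and $X$ is not stably birational to any variety of dimension less than $\lfloor (n-3)/4 \rfloor$.
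\end{ntheorem}

Here it is enough that the coefficients of $f$ be algebraically independent over $\Q$. We also show that $R$-equivalence on $X$ is non-trivial over the function field of $X$. We make no claim for $5 \le n \le 18$, and we do not decide whether $X$ has a decomposition of the diagonal.

For hypersurfaces, stable irrationality in all dimensions was recently proved by Hotchkiss \cite{Hotchkiss} in degree at least five, and by B\"ohning, von Bothmer, Pirutka and Zhang \cite{BBPZ} in degree four. The latter authors construct quartics which are singular along a Segre variety, and whose leading part in the normal directions is a diagonal quadratic form with distinct square-free monomials as coefficients. Such a form is anisotropic. One of its coefficients equals $1$, however, so it becomes isotropic as soon as the term $w^2$ is added.

We overcome this difficulty by using a form which is anisotropic for a global reason. Let $q$ be a very general quadratic form on $\bigwedge^2 \C^6$, and let $Y$ be the generic point of a hyperplane in $\P^5$. Proposition~\ref{p:anisotropic} states that the form
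\begin{equation}\label{e:intro}
w^2 - q(Y \wedge \eta)
\end{equation}
in $w$ and $\eta$, with $\eta$ taken modulo $Y$, has no non-trivial zero. Indeed, a zero would produce a Hodge class that the monodromy of double covers of $\Gr(2,5)$ and $\Gr(2,6)$ does not allow.

No Galois symbol comes attached to \eqref{e:intro}, and so we need an obstruction which depends on anisotropy alone. We introduce the notion of an \define{anisotropic tube} over a non-uniruled variety $B$ (Definition~\ref{d:tube}). Roughly speaking, this is a region in a degenerating family, lying close to $B \times \G_m$, such that the coordinate $\lambda$ on $\G_m$ cannot have odd valuation at the edge of the region. Theorem~\ref{t:tube} states that the points of the region which reduce to the generic point of $B$, and at which $\lambda$ has odd valuation, form a union of $R$-equivalence classes. The proof is a parity computation on the dual graph of a degenerating rational curve. It follows that the dimension of $B$ is a lower bound for the dimension of any variety stably birational to the geometric generic fiber (Corollary~\ref{c:tube}).

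Finally, in Section~\ref{s:quartic} we write down a family of quartic double spaces with an anisotropic tube over the Calabi--Yau hypersurface
\[
y_1 + \frac{1}{y_1} + \cdots + y_{m-1} + \frac{1}{y_{m-1}} + y_m + \frac{\eps}{y_m} = 0 .
\]
The construction uses at least $4m-1$ variables, and \eqref{e:intro} requires $m \ge 5$. This accounts for the number $19$.

Several ingredients have precedents. Anisotropic quadrics over function fields entered the subject through Colliot-Th\'el\`ene and Ojanguren \cite{CTO}. Schreieder \cite{Schreieder} used them to treat hypersurfaces and double covers whose degree is at least logarithmic in the dimension; earlier results on cyclic covers are in \cite{CTP,Okada}. The use of anisotropy to force linear inequalities between valuations appears in \cite{Hotchkiss}. From \cite{BBPZ} we take the device of realizing a quadratic form in the normal directions by products of binomial quadrics, separated by weights. Following a rational curve on a regular model of $\P^1$ is the method of Koll\'ar \cite{Kollar} and Madore \cite{Madore} for specializing $R$-equivalence. That a non-uniruled stratum of a degeneration can obstruct stable rationality is a theme of Nicaise and Ottem \cite{NO}.

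\medskip
\noindent
{\it Notation and conventions.}
All fields have characteristic zero, and varieties are geometrically integral. Valuations are written additively, with $v(0) = \infty$, and the valuation of a vector is the minimum of the valuations of its entries. We write $\F = \bigcup_{N \ge 1} \C((t^{1/N}))$ for the algebraic closure of $\C((t))$.

\section{Quadratic forms and rational curves}\label{s:prelim}

We collect here the standard facts and definitions that will be needed. A reference for quadratic forms is \cite{Lam}.

Call a field extension \define{odd} if it is a purely transcendental extension (possibly trivial) of a finite extension of odd degree. By Springer's theorem, an anisotropic quadratic form remains anisotropic over every odd extension.

\begin{lemma}\label{l:valuation}
Let $v$ be a $\Q$-valued valuation on a field $E$. Let $\phi$ and $\psi$ be quadratic forms over the valuation ring whose reductions are anisotropic over the residue field.
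\begin{enumerate}
\item We have $v(\phi(x)) = 2v(x)$ for every vector $x$. In particular, $\phi$ is anisotropic over $E$.
\item If $v$ is $\Z$-valued and $v(\lambda)$ is odd, then
\[
v(\phi(x) - \lambda\psi(x')) = \min\{2v(x),\ v(\lambda) + 2v(x')\}.
\]
In particular, $\phi \perp -\lambda\psi$ is anisotropic over $E$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first statement, scale a non-zero $x$ so that $v(x) = 0$, and reduce. For the second, if both terms are non-zero, then their valuations have different parities.
\end{proof}

\begin{example}\label{ex:monomial}
A diagonal form over $\C(y_1, \dots, y_r)$ whose coefficients are Laurent monomials, with exponents pairwise distinct modulo $2$, is anisotropic. This follows from Lemma~\ref{l:valuation} by induction on $r$.
\end{example}

Let $X$ be a projective variety over a field $L$. The relation of \define{$R$-equivalence} on $X(L)$ is generated by declaring $g(0)$ and $g(\infty)$ to be equivalent for every morphism $g \colon \P^1_L \to X$. We say that $X$ is a \define{rational retract} of a variety $Z$ if there are dense open sets $U \subseteq X$ and $V \subseteq Z$, and morphisms $U \to V \to U$ whose composition is the identity. Thus $X$ is retract rational when it is a rational retract of a projective space. Over an algebraically closed field, if $X \times \P^a$ is birational to $Y \times \P^r$, then restriction to a general point of $\P^a$ shows that $X$ is a rational retract of $Y \times \P^r$.

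\begin{lemma}\label{l:constant}
Let $B$ be a complex variety which is not uniruled, with function field $K$ and generic point $b \in B(K)$. Let $K'/K$ be finite. If a rational map $\P^1_{K'} \dashrightarrow B_{K'}$ is defined at a closed point $p$ and takes the value $b$ there, then it is constant.
\end{lemma}

\begin{proof}
After enlarging $K'$, we may assume that $p$ is a rational point. Write $K' = \C(T)$. We obtain a rational map $T \times \P^1 \dashrightarrow B$, which is dominant because its restriction to the section $p$ is dominant. If it were non-constant along $\P^1$, then a rational curve would pass through a general point of $B$.
\end{proof}

Our non-uniruled varieties will come from a theorem of Khovanski{\u\i}. A Laurent polynomial is \define{non-degenerate} if, for each face of its Newton polytope (including the polytope itself), the sum of the terms on that face has no critical point on its zero set in the torus.

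\begin{proposition}\cite{Khovanskii}\label{p:genus}
Let $m \ge 2$, and let $B \subseteq \G_m^m$ be defined by a non-degenerate complex Laurent polynomial with $m$-dimensional Newton polytope. Then $B$ is irreducible, and the geometric genus of a smooth compactification of $B$ is the number of interior lattice points of the polytope. In particular, if there is such a point, then $B$ is not uniruled.
\end{proposition}

\section{Anisotropic tubes}\label{s:tubes}

In this section we define anisotropic tubes, and prove that they obstruct retract rationality.

Fix a closed subvariety $B \subseteq \G_m^m$ over $\C$ which has positive dimension and is not uniruled. Let $K = \C(B)$, and let $b = (b_1, \dots, b_m) \in B(K)$ be the generic point. Let $X$ be a smooth projective variety over $\C(t)$, with a dense affine open subset $X^\circ$ and a finite morphism
\begin{equation}\label{e:finite}
(\lambda;\ y_1, \dots, y_m;\ \delta_1, \dots, \delta_\ell) \colon X^\circ \longrightarrow \A^1 \times \G_m^m \times \A^\ell .
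\end{equation}

A \define{valued point} consists of a field $E \supseteq K(t)$, a $\Z$-valued valuation $v$ on $E$ which is trivial on $K$ and satisfies $v(t) > 0$, and a point of $X^\circ(E)$. We use the same letter for a function and for its value at the point. Suppose that $v(y_j - b_j) > 0$ for all $j$. We then call the valued point \define{near} if
\begin{equation}\label{e:near}
|v(\lambda)| < 3v(t) \quad \text{and} \quad v(\delta_i) > 0 \text{ for all } i,
\end{equation}
and \define{deep} if
\begin{equation}\label{e:deep}
|v(\lambda)| \le 2v(t) \quad \text{and} \quad v(\delta_i) \ge v(t) \text{ for all } i.
\end{equation}
For $N \ge 1$, let $L_N = K((s))$ with $t = s^N$ and $v(s) = 1$. Let $\Omega_N \subseteq X^\circ(L_N)$ be the set of deep points at which $v(\lambda)$ is odd.

\begin{definition}\label{d:tube}
The data \eqref{e:finite} form an \define{anisotropic tube} over $B$ if the following hold.
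\begin{enumerate}
\item[(T1)] At every valued point with $v(y_j) = 0$ and $v(\delta_i) > 0$ for all $j$ and $i$, the reduction of $(y_1, \dots, y_m)$ lies on $B$.
\item[(T2)] Every near point at which $v(\lambda)$ is odd, and whose residue field is an odd extension of $K$, is deep.
\item[(T3)] The set $\Omega_N$ is non-empty for every $N \ge 1$.
\end{enumerate}
\end{definition}

Assume from now on that these conditions hold. Fix $N$, write $L = L_N$, and consider a morphism $g \colon \P^1_L \to X_L$ with $g(0) \in \Omega_N$. We regard $\lambda$, $y_j$ and $\delta_i$ as rational functions on $\P^1_L$. Note that $\lambda \ne 0$.

By repeatedly blowing up closed points of $\P^1_{K[[s]]}$, we obtain a regular surface $\cS$ on which the following together have simple normal crossings support: the special fiber, the closures $\sigma_0$ and $\sigma_\infty$ of $0$ and $\infty$, and the divisors of all the non-zero functions among $\lambda, y_j, \delta_i$. By a \emph{component} we mean a component of this support, vertical or horizontal. Each component $C$ defines a valuation $v_C$ on the function field of $\P^1_L$. A vertical component is a projective line over a finite extension of $K$. We call it deep if the image under $g$ of the generic point of $\P^1_L$ is deep with respect to $v_C$. Degrees of closed points and intersection numbers on $\cS$ are taken over $K$.

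\begin{lemma}\label{l:propagate}
Let $C$ be a deep vertical component, and let $C'$ be another component which meets $C$ in a point $p$ of odd degree. Suppose that at least one of $v_C(\lambda)$ and $v_{C'}(\lambda)$ is odd. Then each $y_j$ is a unit at $p$ with value $b_j$, and $v_{C'}$ satisfies the inequalities \eqref{e:deep}. If $C'$ is vertical, then it is deep. If $C'$ is horizontal, then $v_{C'}(\lambda) = 0$.
\end{lemma}

\begin{proof}
Let $x$ and $x'$ be local equations for $C$ and $C'$ at $p$. Every non-zero function among $t, \lambda, y_j, \delta_i$ is a unit times a Laurent monomial in $x$ and $x'$. The restriction of $y_j$ to $C$ is the non-zero constant $b_j$, so both exponents of $y_j$ vanish. This proves the first claim.

For $0 \le \theta \le 1$, define $v_\theta = (1-\theta)v_C + \theta v_{C'}$ on the functions $t, \lambda, \delta_i$. Let $O$ be the set of $\theta \in [0,1)$ for which $v_\theta$ satisfies \eqref{e:near}, and let $Z$ be the set of $\theta \in [0,1]$ for which it satisfies \eqref{e:deep}. Then $O$ is open in $[0,1)$, while $Z$ is closed and contains $0$. Since $v_\theta(t) > 0$ for $\theta < 1$, we have $Z \cap [0,1) \subseteq O$.

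For coprime positive integers $a$ and $a'$, consider the monomial valuation $v$ at $p$ with $v(x) = a$ and $v(x') = a'$. Its residue field is a rational function field over the residue field of $p$, and hence is an odd extension of $K$. It satisfies $v(y_j - b_j) > 0$, and on $t, \lambda, \delta_i$ it agrees with $(a + a')v_\theta$, where $\theta = a'/(a+a')$. By the parity hypothesis, the values of $\theta$ for which $v(\lambda)$ is odd are dense in $[0,1]$. By (T2), such a value lies in $Z$ if it lies in $O$. Hence $O \subseteq Z$.

It follows that $O = Z \cap [0,1)$ is non-empty, open and closed in $[0,1)$. Therefore $Z = [0,1]$, and $v_{C'}$ satisfies \eqref{e:deep}. If $C'$ is horizontal, then $v_{C'}(t) = 0$, and so $v_{C'}(\lambda) = 0$. If $C'$ is vertical, then (T1) shows that the $y_j$ define a rational map from $C'$ to $B$. This map takes the value $b$ at $p$, so it is constant by Lemma~\ref{l:constant}. Thus $v_{C'}(y_j - b_j) > 0$ for all $j$, and $C'$ is deep.
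\end{proof}

\begin{theorem}\label{t:tube}
If $X$ has an anisotropic tube, then $\Omega_N$ is a union of $R$-equivalence classes of $X(L_N)$ for every $N \ge 1$.
\end{theorem}

\begin{proof}
With $g$ and $\cS$ as above, we must show that $g(\infty) \in \Omega_N$. Let $\Delta$ be the sum of the deep vertical components $C$ for which $v_C(\lambda)$ is odd. We claim that
\begin{equation}\label{e:even}
\Delta \cdot C' \equiv 0 \pmod 2 \quad \text{for every vertical component } C'.
\end{equation}
If $C'$ is not deep, then it is not a component of $\Delta$, and by Lemma~\ref{l:propagate} it meets $\Delta$ only in points of even degree. Suppose that $C'$ is deep. A component with odd coefficient in $\dv(\lambda) - \Delta$ is a component along which $\lambda$ has odd order, and which is either horizontal, or vertical and not deep. In particular it differs from $C'$, and by Lemma~\ref{l:propagate} it meets $C'$ only in points of even degree. Hence $(\dv(\lambda) - \Delta) \cdot C'$ is even. Since $\dv(\lambda) \cdot C' = 0$, this proves \eqref{e:even}.

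The divisor of the coordinate function of $\P^1_L$ is $\sigma_0 - \sigma_\infty$ plus a vertical divisor, and it has intersection number zero with $\Delta$. By \eqref{e:even},
\begin{equation}\label{e:sections}
\Delta \cdot \sigma_0 \equiv \Delta \cdot \sigma_\infty \pmod 2 .
\end{equation}

A section meets exactly one vertical component. This component has multiplicity one, and the intersection is a point of degree one. Let $C_0$ and $C_\infty$ be the components which meet $\sigma_0$ and $\sigma_\infty$. If a rational function $u$ on $\P^1_L$ is regular at $0$, then $v_{C_0}(u - u(0))$ tends to infinity as we repeatedly blow up the closed point of $\sigma_0$. Since $g(0) \in \Omega_N$, we may therefore choose $\cS$ so that $C_0$ is deep and $v_{C_0}(\lambda)$ is odd. Then $\Delta \cdot \sigma_0 = 1$, and \eqref{e:sections} shows that $C_\infty$ is a component of $\Delta$.

Now apply Lemma~\ref{l:propagate} to $C_\infty$ and $\sigma_\infty$. At their point of intersection, $y_j$ is a unit with value $b_j$, the function $\delta_i/t$ is regular, and $\lambda$ is a unit times $s^a$, with $a$ odd and $|a| \le 2N$. Since \eqref{e:finite} is finite, $g(\infty)$ lies in $X^\circ(L)$. Restricting these functions to $\sigma_\infty$ shows that $g(\infty) \in \Omega_N$.
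\end{proof}

\begin{corollary}\label{c:tube}
Suppose that $X$ has an anisotropic tube over $B$.
\begin{enumerate}
\item If $X_\F$ is a rational retract of $Y \times \P^r$ for a variety $Y$ over $\F$, then $\dim Y \ge \dim B$.
\item The generic point of $X_\F$ is not $R$-equivalent over $\F(X)$ to any point of $X(\F)$.
\end{enumerate}
\end{corollary}

\begin{proof}
The set $\Omega_N$ is non-empty and open in the $s$-adic topology. As $X$ is smooth, the implicit function theorem shows that $\Omega_N$ is Zariski dense. Moreover, if a point of $\Omega_N$ is defined over an intermediate field $\C((s)) \subseteq L' \subseteq L_N$, then the residue field of $L'$ contains every $b_j$. Elements with algebraically independent residues over $\C$ are algebraically independent over $\C((s))$, and hence
\begin{equation}\label{e:trdeg}
\operatorname{trdeg}\bigl(L'/\C((s))\bigr) \ge \dim B .
\end{equation}

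For the first statement, let $\iota \colon U \to V$ and $\rho \colon V \to U$ exhibit the retraction. Choose $N$ so that $Y$, $U$, $V$, $\iota$ and $\rho$ are defined over $\C((s))$. Take $P \in \Omega_N \cap U(L_N)$ and write $\iota(P) = (y, a)$. There is a point $a_0 \in \P^r(\C)$ with $(y, a_0) \in V$. Applying $\rho$ to a line through $a$ and $a_0$ shows that $P$ is $R$-equivalent to $\rho(y, a_0)$, which therefore lies in $\Omega_N$. This point is defined over the field generated over $\C((s))$ by the coordinates of $y$, so \eqref{e:trdeg} gives $\dim Y \ge \dim B$.

For the second statement, a chain of rational curves from the generic point to a point $P_0 \in X(\F)$ would spread out over a dense open subset $U \subseteq X_\F$. All of these data would be defined over $\C((s))$ for some $N$. Specializing to a point of $\Omega_N \cap U(L_N)$ would give $P_0 \in \Omega_N$, which contradicts \eqref{e:trdeg}.
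\end{proof}

\section{Hodge classes on double covers of Grassmannians}\label{s:hodge}

Our aim in this section is to prove that the form \eqref{e:intro} is anisotropic. We use Picard--Lefschetz theory as presented in \cite[Chapters 2 and 3]{VoisinBook}.

Let $r \in \{5, 6\}$. Let $G_r = \Gr(2, r)$ in its Pl\"ucker embedding, and let $d = 2r - 4$ be its dimension. Let $T$ be the total space of $\O_{G_r}(1)$, with fiber coordinate $w$. A general quadratic form $q$ on $\bigwedge^2 \C^r$ defines a smooth divisor $D \subseteq G_r$ and a smooth double cover
\[
\pi \colon M_r = \{ w^2 = q \} \subseteq T \longrightarrow G_r .
\]
A superscript $-$ will denote the part of rational homology or cohomology on which $w \mapsto -w$ acts by $-1$.

\begin{remark}\label{r:middle}
Let $M$ be a double cover of a smooth projective variety, branched along a smooth ample divisor. Then $H^i(M)^-$ is both the ordinary and the compactly supported cohomology of a local system on the complement of the branch divisor. This complement is affine, so $H^i(M)^- = 0$ for $i \ne \dim M$.
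\end{remark}

\begin{lemma}\label{l:NL}
If $q$ is very general, then every Hodge class in $H^d(M_r, \Z)$ lies in $\pi^* H^d(G_r, \Z)$.
\end{lemma}

\begin{proof}
The variety $T$ is the projective cone over $G_r$ with its vertex removed. After completing the square in $w$, a general quadric section of this cone has the form $M_r$. The Lefschetz theorem for a general hyperplane section of a smooth quasi-projective variety \cite[Part II, \S 1.2]{GM} gives $H_i(T, M_r; \Z) = 0$ for $i \le d$. Hence $H^{d+1}(T, M_r; \Z)$ is torsion-free, and so is the cokernel of $\pi^*$ in degree $d$. It therefore suffices to show that the space $W$ of Hodge classes in $H^d(M_r)^-$ is zero.

We first show that $H_d(M_r)^-$ lies in the span of the vanishing cycles. Choose a general pencil $q + cq_1$, and set
\[
\cM = \{ w^2 = q + cq_1 \} \subseteq T \times \A^1 .
\]
This variety is smooth of dimension $d+1$, because $\{q = 0\}$ and $\{q_1 = 0\}$ are transverse in $G_r$. The map $c \colon \cM \to \A^1$ is proper with non-degenerate critical points, so the vanishing cycles span the kernel of $H_d(M_r) \to H_d(\cM)$. We claim that $H_d(\cM)^- \cong H_c^{d+2}(\cM)^-$ is zero. The open subset $\{q_1 \ne 0\}$ of $\cM$ is the total space of a line bundle, and the involution acts trivially on its compactly supported cohomology. Its complement is $M' \times \A^1$, where $M'$ is the restriction of $M_r$ to $\{q_1 = 0\}$. Since $\dim M' = d-1$, Remark~\ref{r:middle} gives
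\[
H_c^{d+2}(M' \times \A^1)^- \cong H^d(M')^- = 0,
\]
and the claim follows.

The forms $q$ for which $D$ is singular make up an irreducible hypersurface, since a dual variety is irreducible. Hence all vanishing cycles are conjugate, up to sign, under monodromy. As $q$ is very general, $W$ is stable under monodromy. Suppose that $W \ne 0$. The intersection form on $H^d(M_r)^-$ is non-degenerate, so some element of $W$ pairs non-trivially with a vanishing cycle. By the Picard--Lefschetz formula, $W$ contains this vanishing cycle, and hence all of them. Thus $W = H^d(M_r)^-$. This is impossible, because $H^d(M_r)^-$ has a non-zero summand of type $(r-3, r-1)$ by Proposition~\ref{p:hodge}.
\end{proof}

\begin{proposition}\label{p:anisotropic}
Let $q$ be a very general quadratic form on $\bigwedge^2 \C^6$. Then the quadratic form
\[
w^2 - q\bigl( (1, y_1, y_2, y_3, y_4, 0) \wedge (0, \eta_1, \dots, \eta_5) \bigr)
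\]
in the variables $w, \eta_1, \dots, \eta_5$ is anisotropic over $\C(y_1, y_2, y_3, y_4)$.
\end{proposition}

\begin{proof}
Let $H \subseteq \P^5$ be the hyperplane on which the last coordinate vanishes. The lines contained in $H$ form a copy of $G_5$, of codimension two in $G_6$. The restriction of $q$ is again very general, so Lemma~\ref{l:NL} applies to both $M_6$ and $M_5 = \pi^{-1}(G_5)$. The incidence variety
\[
I = \{ (y, l) \in H \times G_6 \mid y \in l \}
\]
is the blow-up of $G_6$ along $G_5$. Since $\pi$ is flat, $J = I \times_{G_6} M_6$ is the blow-up of $M_6$ along $M_5$. We have decompositions of Hodge structures
\begin{align*}
H^8(I, \Z) &= H^8(G_6, \Z) \oplus H^6(G_5, \Z)(-1), \\
H^8(J, \Z) &= H^8(M_6, \Z) \oplus H^6(M_5, \Z)(-1),
\end{align*}
which are compatible with pullback along the double cover $J \to I$. By Lemma~\ref{l:NL}, every Hodge class in $H^8(J, \Z)$ is pulled back from $H^8(I, \Z)$. Consequently, any two four-dimensional subvarieties of the eightfold $J$ have even intersection number.

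The generic fiber of $J \to H$ is the four-dimensional projective quadric defined by the form in the statement. A rational point of this quadric would give a rational section of $J \to H$. Its closure would have intersection number $1$ with a general fiber, which is a contradiction.
\end{proof}

\section{Applications to quartic double spaces}\label{s:quartic}

We now construct a quartic double space over $\C(t)$ with an anisotropic tube, and deduce the main theorem. Fix $n \ge 19$, and write
\[
n = 4m - 1 + k, \qquad m \ge 5, \qquad 0 \le k \le 3 .
\]
Fix $q$ as in Proposition~\ref{p:anisotropic}. Let $k_0 \subseteq \C$ be a countable algebraically closed field containing its coefficients, and choose $\eps \in \C$ transcendental over $k_0$. Define $B \subseteq \G_m^m$ by
\begin{equation}\label{e:B}
\sum_{j=1}^{m-1} \Bigl( y_j + \frac{1}{y_j} \Bigr) + y_m + \frac{\eps}{y_m} = 0 .
\end{equation}

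\begin{lemma}\label{l:B}
The hypersurface $B$ is irreducible and is not uniruled.
\end{lemma}

\begin{proof}
The Newton polytope is the cross-polytope, which has the origin in its interior. The terms on a proper face have affinely independent exponents, so the non-degeneracy condition holds on that face. The critical values of the whole Laurent polynomial have the form $2a \pm 2\sqrt{\eps}$ with $a \in \Z$, and are non-zero. Hence Proposition~\ref{p:genus} applies.
\end{proof}

We name the $n$ coordinates of $\A^n$ as follows:
\[
\lambda; \quad y_1, \dots, y_m; \quad x_1, \dots, x_m; \quad z_1, \dots, z_{m-1}; \quad u_2, \dots, u_m; \quad r_1, \dots, r_k .
\]
It is convenient to set $y_0 = 1$, $u_1 = y_1$, and
\begin{equation}\label{e:zm}
z_m = -\eps^{-1} ( y_1 + \dots + y_m + z_1 + \dots + z_{m-1} ).
\end{equation}
Let $R$ be the coordinate ring of $\A^n_\C$ with $y_1, \dots, y_m$ inverted. Consider the functions
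\begin{align*}
d_j &= x_j - \lambda y_j && (1 \le j \le m), \\
e_j &= y_j z_j - 1 && (1 \le j \le m), \\
c_j &= u_j - y_{j-1} y_j && (2 \le j \le m).
\end{align*}
Let $\delta_1, \dots, \delta_\ell$ be the sequence
\[
d_1, \dots, d_m, \quad e_1,\ c_2,\ e_2,\ c_3,\ e_3,\ \dots,\ c_m,\ e_m, \quad r_1, \dots, r_k ,
\]
in this order. To each $\delta_i$ with $i \ge 6$ we attach a polynomial $Q_i$ of degree four and a Laurent monomial $a_i$, according to the table below. Here $\sigma(j) = j$ for $j < m$, and $\sigma(m) = 1$. Only the first $k$ of the last three rows are used.
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{l|l|l}
\delta_i & Q_i & a_i \\ \hline
d_j \ \ (j \ge 6) & (x_j - \lambda y_j)(y_{j-1} x_j - x_{j-1} y_j) & y_{j-1} \\
e_j & (x_j z_j - \lambda)(u_j z_j - y_{j-1}) & \lambda y_{j-1} \\
c_j & x_{\sigma(j)} (z_{j-1} u_j^2 - 2 y_j u_j + y_{j-1} y_j^2) & \lambda y_{\sigma(j)} / y_{j-1} \\
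r_1 & x_1 y_3 r_1^2 & \lambda y_1 y_3 \\
r_2 & x_2 y_4 r_2^2 & \lambda y_2 y_4 \\
r_3 & x_3 u_2 r_3^2 & \lambda y_1 y_2 y_3
\end{array}
\]
Writing $Y = (1, y_1, \dots, y_5)$, we also set
\[
Q_0 = q\bigl( Y \wedge (\lambda, x_1, \dots, x_5) \bigr), \qquad Q_\infty = x_1 (y_2 + x_2)(y_4 + x_4).
\]

\begin{lemma}\label{l:triangular}
We have $Q_0 = q(Y \wedge (0, \delta_1, \dots, \delta_5))$, and the following congruences hold in $R$:
\begin{align*}
Q_i &\equiv a_i \delta_i^2 \mod (\delta_1, \dots, \delta_{i-1}) \qquad (6 \le i \le \ell), \\
Q_\infty &\equiv \lambda y_1 y_2 y_4 (1 + \lambda)^2 \mod (\delta_1, \dots, \delta_5).
\end{align*}
\end{lemma}

\begin{proof}
The formula for $Q_0$ holds because $Y \wedge Y = 0$. For the first three rows of the table, set $c_1 = 0$ and use the identities
\begin{align*}
y_{j-1} x_j - x_{j-1} y_j &= y_{j-1} d_j - y_j d_{j-1}, \\
x_j z_j - \lambda &= \lambda e_j + z_j d_j, \\
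u_j z_j - y_{j-1} &= y_{j-1} e_j + z_j c_j, \\
y_{j-1} (z_{j-1} u_j^2 - 2 y_j u_j + y_{j-1} y_j^2) &= c_j^2 + u_j^2 e_{j-1}.
\end{align*}
Everything else follows from $x_j = \lambda y_j + d_j$ and $u_2 = y_1 y_2 + c_2$.
\end{proof}

We sort the leading terms above by their degree in $\lambda$. This gives two quadratic forms over $\C[y_1^{\pm 1}, \dots, y_m^{\pm 1}]$:
\begin{align*}
\phi(w, \eta_1, \dots, \eta_m) &= w^2 - q\bigl( Y \wedge (0, \eta_1, \dots, \eta_5) \bigr) - \sum_{j=6}^m y_{j-1} \eta_j^2, \\
\psi(\eta_{m+1}, \dots, \eta_\ell, \eta_\infty) &= \sum_{i = m+1}^{\ell} \frac{a_i}{\lambda} \, \eta_i^2 + y_1 y_2 y_4 \, \eta_\infty^2 .
\end{align*}

\begin{lemma}\label{l:forms}
The forms $\phi$ and $\psi$ are anisotropic over $K = \C(B)$.
\end{lemma}

\begin{proof}
Observe that $\psi$ does not involve $y_m$, and that $\phi$ is polynomial in $y_m$. We first show that, after setting $y_m = 0$, both forms are anisotropic over $\C(y_1, \dots, y_{m-1})$.

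Modulo squares, the coefficients of $\psi$ occur, each at most once, in the list
\begin{gather*}
1,\ y_1,\ \dots,\ y_{m-1}; \qquad y_1 y_2,\ y_2 y_3,\ \dots,\ y_{m-2} y_{m-1},\ y_{m-1} y_1; \\
y_1 y_3,\ y_2 y_4,\ y_1 y_2 y_3; \qquad y_1 y_2 y_4 .
\end{gather*}
These monomials are distinct because $m - 1 \ge 4$, so Example~\ref{ex:monomial} applies. If $m = 5$, the assertion for $\phi$ is Proposition~\ref{p:anisotropic}. If $m \ge 6$, then $\phi$ does not involve $y_m$. Its restriction to the variables $w, \eta_1, \dots, \eta_5$ has anisotropic reduction modulo $y_5$, again by Proposition~\ref{p:anisotropic}. We then apply Lemma~\ref{l:valuation}(2) successively to the $y_j$-adic valuation on $\C(y_1, \dots, y_j)$, for $j = 5, \dots, m-1$.

Let $k_1$ be the algebraic closure of $k_0(\eps)$ in $\C$, and let $E$ be the field of Puiseux series in $\eps$ with coefficients in $k_0(y_1, \dots, y_{m-1})$. Embed $k_1$ into the Puiseux series with coefficients in $k_0$. Equation \eqref{e:B} reads
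\[
y_m^2 + \Bigl( \sum_{j < m} (y_j + y_j^{-1}) \Bigr) y_m + \eps = 0,
\]
and by Hensel's lemma it has a root $y_m \in E$ of positive valuation. This embeds $k_1(B)$ into $E$. By the previous paragraph and Lemma~\ref{l:valuation}(1), both forms are anisotropic over $E$, and hence over $k_1(B)$.

Finally, a non-trivial zero over $\C(B)$ would, after clearing denominators, be defined over $k_1[B] \otimes_{k_1} S$ for a finitely generated $k_1$-subalgebra $S \subseteq \C$. Specializing at a general $k_1$-point of $S$ would give a non-trivial zero over $k_1(B)$.
\end{proof}

We next choose weights. Using Lemma~\ref{l:triangular}, fix elements $g_{il}$ and $g_{\infty l}$ of $R$ with
\[
Q_i = a_i \delta_i^2 + \sum_{l < i} g_{il} \delta_l, \qquad
Q_\infty = \lambda y_1 y_2 y_4 (1 + \lambda)^2 + \sum_{l \le 5} g_{\infty l} \delta_l .
\]
Let $\gamma \ge 0$ be an integer bounding the total degrees of all these elements in the coordinates other than the $y_j$. Choose positive integers $N_1, \dots, N_\ell$ such that
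\[
N_1 = \dots = N_5, \qquad N_\ell \ge 3\gamma + 5, \qquad N_{i-1} \ge 2N_i + 3\gamma + 5 \ \text{ for } 6 \le i \le \ell .
\]
Let $h$ be a complex polynomial of degree four on $\A^n$ whose coefficients, one for each monomial of degree at most four, are algebraically independent over $k_0(\eps)$. Set
\begin{equation}\label{e:ft}
f_t = t^{-2N_1} Q_0 + \sum_{i=6}^{\ell} t^{-2N_i} Q_i + t^2 Q_\infty + \lambda^2 + t^{18} h .
\end{equation}
The coefficients of $f_t$ are algebraically independent over $k_0(\eps, t)$, and in particular over $\Q$. Hence $w^2 = f_t$ defines a smooth quartic double space $X$ of dimension $n$ over $\C(t)$. Let $X^\circ \subseteq X$ be the inverse image of $\{ y_1 \cdots y_m \ne 0 \} \subseteq \A^n$.

\begin{proposition}\label{p:tube}
The functions $\lambda$, $y_j$ and $\delta_i$ on $X^\circ$ form an anisotropic tube over $B$.
\end{proposition}

\begin{proof}
The ring $R$ is generated by $\lambda$, the $y_j^{\pm 1}$ and the $\delta_i$, so \eqref{e:finite} is finite. If $v(y_j) = 0$ and $v(e_j) > 0$, then $z_j$ and $1/y_j$ have the same reduction. Substituting into \eqref{e:zm} gives \eqref{e:B}, which proves (T1).

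For (T2), consider a near point at which $v(\lambda)$ is odd, and whose residue field is an odd extension of $K$. Write $\tau = v(t)$, and put
\[
\eta_i = t^{-N_i} \delta_i \quad (1 \le i \le \ell), \qquad \eta_\infty = t(1 + \lambda).
\]
The equation $w^2 = f_t$ becomes
\begin{equation}\label{e:main}
\phi(w, \eta_1, \dots, \eta_m) - \lambda \psi(\eta_{m+1}, \dots, \eta_\ell, \eta_\infty) = \lambda^2 + \Xi,
\end{equation}
where
\[
\Xi = \sum_{i=6}^{\ell} \sum_{l < i} t^{N_l - 2N_i} g_{il} \, \eta_l + \sum_{l \le 5} t^{N_l + 2} g_{\infty l} \, \eta_l + t^{18} h .
\]
Let $\mu$ be the valuation of the left-hand side of \eqref{e:main}. Since $y_j$ reduces to $b_j$, Lemma~\ref{l:forms} and Springer's theorem show that $\phi$ and $\psi$ have anisotropic reductions. Thus Lemma~\ref{l:valuation}(2) computes $\mu$, and it gives
\begin{equation}\label{e:eta}
2v(\eta_l) \ge \mu - |v(\lambda)| \qquad (1 \le l \le \ell).
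\end{equation}
As $v(\lambda) \ne 0$, we have $v(1 + \lambda) = \min\{0, v(\lambda)\}$. The same lemma therefore gives
\begin{equation}\label{e:mu}
\mu \le v(\lambda) + 2v(\eta_\infty) = 2\tau + 2v(\lambda) - |v(\lambda)| < 5\tau .
\end{equation}

We now estimate $\Xi$. By \eqref{e:near}, the coordinates $y_j$, $z_j$ and $u_j$ are units, the $r_j$ have positive valuation, and $\lambda$ and the $x_j$ have valuation greater than $-3\tau$. Hence $v(t^{18}h) \ge 6\tau > \mu$, and each $g_{il}$ and $g_{\infty l}$ has valuation at least $-3\gamma\tau$. By the choice of the $N_i$, each of the other terms of $\Xi$ has valuation at least $5\tau + v(\eta_l)$ for some $l$. By \eqref{e:eta} and \eqref{e:mu},
\[
5\tau + v(\eta_l) \ge 5\tau + \frac{\mu - 3\tau}{2} = \frac{\mu + 7\tau}{2} > \mu .
\]
Thus $v(\Xi) > \mu$, and \eqref{e:main} forces $\mu = 2v(\lambda)$. Now \eqref{e:mu} yields $|v(\lambda)| \le 2\tau$. Then \eqref{e:eta} yields $v(\eta_l) \ge -3\tau$, so that $v(\delta_l) \ge (N_l - 3)\tau \ge \tau$. Hence the point is deep.

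For (T3), let $t = s^N$, and consider the point of $\A^n(K((s)))$ with coordinates
\[
\lambda = s, \quad y_j = b_j, \quad x_j = s b_j, \quad z_j = 1/b_j, \quad u_j = b_{j-1} b_j, \quad r_j = 0 .
\]
Every $\delta_i$ vanishes at this point; for $e_m$, this is equation \eqref{e:B}. By Lemma~\ref{l:triangular}, the value of $f_t$ is
\[
s^2 + s^{2N+1} b_1 b_2 b_4 (1 + s)^2 + s^{18N} h \ \in \ s^2 \bigl( 1 + sK[[s]] \bigr),
\]
which is a square. The point therefore lifts to $X^\circ(L_N)$, and the lift lies in $\Omega_N$.
\end{proof}

\begin{theorem}\label{t:main}
Let $n \ge 19$, and let $f$ be a complex polynomial of degree four in $n$ variables whose coefficients are algebraically independent over $\Q$. Let $X_f$ be the quartic double space $w^2 = f$. If $X_f$ is a rational retract of $Y \times \P^r$, and in particular if $X_f$ is stably birational to $Y$, then
\[
\dim Y \ge \Bigl\lfloor \frac{n-3}{4} \Bigr\rfloor .
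\]
Hence $X_f$ is neither retract rational nor stably rational. Moreover, $X_f$ has more than one $R$-equivalence class over its function field.
\end{theorem}

\begin{proof}
We have $\dim B = m - 1 = \lfloor (n-3)/4 \rfloor$. By Proposition~\ref{p:tube} and Corollary~\ref{c:tube}, the conclusions hold for the quartic double space $X_\F$ defined by \eqref{e:ft}. The fields $\F$ and $\C$ are algebraically closed, and both have the cardinality of the continuum. The coefficients of $f_t$ are algebraically independent over $\Q$, as are those of $f$. Hence there is an isomorphism of fields $\F \cong \C$ which carries $f_t$ to $f$. It identifies $X_\F$ with $X_f$, and it preserves all the properties in the statement.
\end{proof}

\begin{example}
When $n = 19$, we have $m = 5$ and $k = 0$. The variety $B$ is an open subset of a fourfold of multidegree $(2,2,2,2,2)$ in $(\P^1)^5$. The form $\phi$ has rank $6$, and
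\[
\psi \cong \langle 1,\ y_1,\ y_2,\ y_3,\ y_4,\ y_1y_2,\ y_2y_3,\ y_3y_4,\ y_1y_4,\ y_1y_2y_4 \rangle .
\]
A very general quartic double space of dimension $19$ is therefore not stably birational to any variety of dimension at most three.
\end{example}

\section{Open problems}\label{s:open}

We close with some questions that the argument leaves unanswered.

\begin{enumerate}
\item Is a very general quartic double space of dimension $5 \le n \le 18$ stably irrational? To lower the bound by the present method, one could look for a version of Proposition~\ref{p:anisotropic} over a base of smaller dimension.

\item Do the varieties in Theorem~\ref{t:main} have an integral decomposition of the diagonal? The congruence \eqref{e:sections} makes sense for curves of any genus, but Lemma~\ref{l:propagate} uses the rationality of the vertical components.

\item Can a very general quartic double space of large dimension be stably birational to any variety of smaller dimension?
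\end{enumerate}

\appendix

\section{Two Hodge numbers}\label{s:appendix}

This appendix supplies the computation used at the end of the proof of Lemma~\ref{l:NL}. We keep the notation of Section~\ref{s:hodge}. The variety $M_5$ is a Gushel--Mukai sixfold, and its Hodge numbers are known \cite{DK}. We treat both values of $r$ together.

\begin{proposition}\label{p:hodge}
The summand of type $(r-3, r-1)$ in $H^{2r-4}(M_r)^-$ has dimension $1$ if $r = 5$, and dimension $16$ if $r = 6$.
\end{proposition}

\begin{proof}
Write $\Omega^p$ for the sheaf of $p$-forms on $G_r$. The anti-invariant part of $\pi_* \Omega^p_{M_r}$ is $\Omega^p(\log D)(-1)$ \cite[Lemma 3.16]{EV}. By Remark~\ref{r:middle}, the dimension in question is $(-1)^{r-1} \chi(\Omega^{r-3}(\log D)(-1))$. The exact sequences
\begin{gather*}
0 \to \Omega^p \to \Omega^p(\log D) \to \Omega_D^{p-1} \to 0, \\
0 \to \Omega^{p-1}(\log D)(-2) \to \Omega^{p-1} \to \Omega_D^{p-1} \to 0
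\end{gather*}
give, by induction on $p$,
\begin{multline}\label{e:chi}
\chi(\Omega^p(\log D)(-1)) \\ = \sum_{j=0}^p (-1)^j \bigl[ \chi(\Omega^{p-j}(-1-2j)) + \chi(\Omega^{p-1-j}(-1-2j)) \bigr].
\end{multline}

We evaluate the terms by Bott's theorem \cite{Bott}. The bundle $\Omega^p(-a)$ has one irreducible summand for each partition $\nu = (\nu_1, \nu_2)$ of $p$ with $\nu_1 \le r - 2$. Let $\nu'$ be the transposed partition, and form the sequence
\[
(r - a - \nu_2,\ \ r - 1 - a - \nu_1;\ \ \nu'_1 + r - 2,\ \ \nu'_2 + r - 3,\ \ \dots,\ \ \nu'_{r-2} + 1).
\]
If two entries are equal, the summand has no cohomology. Otherwise it has cohomology in a single degree, namely the number of pairs of entries which occur in increasing order. This cohomology is one-dimensional when the entries form a set of consecutive integers. The sequences that we need are the following.
\[
\renewcommand{\arraystretch}{1.2}
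\begin{array}{l|l|l}
 & r = 5 & r = 6 \\ \hline
\Omega^3(-1) & & (5,1;5,4,3,1),\ (4,2;6,4,2,1) \\
\Omega^2(-1) & (4,1;4,3,1),\ (3,2;5,2,1) & (5,2;5,4,2,1),\ (4,3;6,3,2,1) \\
\Omega^1(-1) & (4,2;4,2,1) & \\
\Omega^2(-3) & & (3,0;5,4,2,1),\ (2,1;6,3,2,1) \\
\Omega^1(-3) & (2,0;4,2,1) & (3,1;5,3,2,1) \\
\Omega^1(-5) & & (1,-1;5,3,2,1)
\end{array}
\]
The only sequence without a repeated entry is $(3,0;5,4,2,1)$. It has six increasing pairs, so $\chi(\Omega^2(-3)) = 1$ on $G_6$. Since the canonical bundle of $G_r$ is $\O(-r)$, we also have $\chi(\O(-a)) = 0$ for $0 < a < r$, together with $\chi(\O(-5)) = 1$ on $G_5$ and $\chi(\O(-7)) = 15$ on $G_6$. Thus \eqref{e:chi} equals $1$ for $(r,p) = (5,2)$, and $-1 - 15 = -16$ for $(r,p) = (6,3)$.
\end{proof}

\end{document}
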